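# Ricci flow and the number of triangulated 3-spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is open whether the number of triangulated 3-spheres with $N$ tetrahedra is exponentially bounded, or even $N^{o(N)}$. We prove that at most $\exp\big(C_\varepsilon N(\log NW)^{1/2+\varepsilon}\big)$ of them can be swept out by 2-spheres of area at most $W$. This is $N^{o(N)}$ whenever $\log W\le(\log N)^{2-\alpha}$ for a fixed $\alpha>0$. In particular it covers all spheres with a shellable subdivision of polynomial size. The proof encodes a triangulation by its Ricci flow, read backwards from extinction. We also disprove Mogami's 1995 conjecture for 3-spheres.

## 1. Introduction

Let $s(N)$ be the number of isomorphism types of simplicial 3-spheres with $N$ tetrahedra. Ambjørn, Durhuus and Jónsson [ADJ] and Gromov [G2] asked whether $s(N)\le C^N$. The question is open [DP].

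**Known results.** All known general bounds have the form $N^{cN}$. Rivasseau [R] obtained the exponent $1/3$, and Danielsson [Da] announced $0.31$. Chapuy and Perarnau [CP] obtained $1/6$ for coloured triangulations.

Exponential bounds are known for special classes, including:

- locally constructible spheres, and hence shellable ones [DJ, BZ];
- Mogami spheres, also called 2-LC spheres [M, BP];
- geometric triangulations [AB].

The first class gives the bound $e^{O(m)}$ for spheres having a shellable subdivision with $m$ tetrahedra. This says nothing once $m$ is much larger than $N\log N$.

Benedetti [Be] showed that some 3-balls are not Mogami. Whether every 3-sphere is Mogami remained open [DP, §1]. A positive answer would have given $s(N)\le C^N$.

**New results.** Give a triangulated 3-sphere $T$ the metric in which every tetrahedron is regular with unit edges. A *sweepout* is a piecewise smooth map $F:S^2\times[0,1]\to|T|$ that is constant on each end and induces a map $S^3\to|T|$ of degree $\pm1$. The *width* of $T$ is
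$$\inf_F\ \max_s\ \operatorname{Area}F(\cdot,s).$$

**Theorem 1.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $N,W\ge2$, the number of triangulated 3-spheres with $N$ tetrahedra and width at most $W$ is at most*
$$\exp\big(C_\varepsilon\,N\,(\log NW)^{1/2+\varepsilon}\big).$$

**Corollary 2.** *The same bound, with $m$ in place of $W$, holds for the spheres having a subdivision $T'$ with at most $m$ tetrahedra such that either*

1. *$T'$ is shellable, or*
2. *$T'$ minus one tetrahedron embeds linearly in $\mathbb R^3$.*

So the count is $N^{o(N)}$ for subdivisions of size up to $\exp((\log N)^{2-\alpha})$, instead of $o(N\log N)$. For spheres whose $j$-th barycentric subdivision is shellable, the bound $\exp(O(24^jN))$ becomes $\exp\big(O(N(j+\log N)^{1/2+\varepsilon})\big)$.

Every triangulated 3-sphere is obtained from a tree of tetrahedra by gluing boundary triangles in pairs, one pair at a time. It is *Mogami* if this can be done so that each pair shares a vertex at the moment it is glued.

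**Theorem 3.** *Not every 3-sphere is Mogami. More precisely:*

1. *There is $c>0$ such that, for infinitely many $N$, some sphere with $N$ tetrahedra and width $O(N)$ requires at least $cN$ gluings of disjoint triangles.*
2. *If $a(N)$ counts Mogami spheres, then $\limsup a(N)^{1/N}<\limsup s(N)^{1/N}$.*

These results do not settle whether $s(N)\le C^N$. The bound of Theorem 1 is superexponential, and it needs a bound on the width. King's triangulations with exponential bridge number [K] show that small shellable subdivisions need not exist.

**Method.** We run Ricci flow with surgery, which becomes extinct after $O(\log NW)$ units of logarithmic time. The non-collapsed part is recorded by a graph, and monotonicity of volume shows that this graph changes slowly. We describe the changes backwards in time, starting from the empty graph.

The main difficulty is to restore the parts that were lost by collapsing. For this we prove that collapsed regions of a homology sphere have small separators.

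Throughout, $\log$ has base 2. From §5 on, constants may depend on $\varepsilon$.

## 2. A metric of bounded geometry

**Lemma 4.** *To each $T$ one can associate a triangulation $T^*$ of $S^3$, with simplices labelled from a fixed finite set, such that:*

- *$T^*$ has $O(N)$ tetrahedra and bounded vertex degrees;*
- *the labelled complex $T^*$ determines $T$;*
- *there is a piecewise smooth $N^{O(1)}$-Lipschitz map $|T|\to|T^*|$ of degree one.*

*Proof.* We first show that a triangulated circle or 2-sphere, with bounded degrees and $q$ vertices, bounds a ball of bounded degree and size $O(q)$ in which it has a $q^{O(1)}$-Lipschitz null-homotopy.

For a circle, attach annuli that halve its length, and cone off when the length is bounded.

For a 2-sphere, fix a degree bound $d\ge10^5$ and attach a layer in three steps.

1. Attach a product collar.
2. Choose an independent set of at least $q/28$ vertices of degree at most 6, and remove each by an edge contraction. Degrees at most triple.
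3. Split each vertex of degree above $d/4$ into at most 30 vertices of degree at most $d/4$. There are at most $24q/d$ such vertices, and the splittings at most double the other degrees.

Each move is realized by attaching boundedly many tetrahedra, and the moves can be made in boundedly many rounds of disjoint moves. The new sphere has degrees at most $d$ and at most $(1-1/56)q$ vertices. Repeat, and cone off when the size is bounded. Each of the $O(\log q)$ layers deformation retracts onto its inner boundary with bounded Lipschitz constant. This gives the null-homotopy.

Now remove from $|T|$ a standard regular neighbourhood of its 1-skeleton. It consists of a cylinder $D^2\times I$ for each edge and a ball for each vertex. What remains is $N$ congruent polyhedra glued in the pattern of $T$. Subdivide them barycentrically and label the simplices by type.

Refill the cylinders with the discs above times $I$, and then refill the vertex balls. The null-homotopies extend the identity over the cylinders and then over the balls. ∎

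Smoothing a triangulated 3-manifold is a local construction [Th, §3.10], and only finitely many local configurations occur in the complexes $T^*$. Hence $|T^*|$ is uniformly bi-Lipschitz, by a piecewise smooth map, to a Riemannian sphere with uniformly bounded curvature and injectivity radius uniformly bounded below.

Let $g_T$ be this metric multiplied by a large constant, which is fixed in §5. Its volume is $O(N)$. Piecewise smooth sweepouts can be smoothed with arbitrarily small increase in maximal area. So if $T$ has width at most $W$, then $g_T$ has width at most $N^{O(1)}W$.

## 3. The flow

Let $\bar g(t)$ be Perelman's Ricci flow with surgery starting at $g_T$, with sufficiently fine cutoff. As in [KL], only regions of high curvature are discarded. We may assume $g_T$ is normalized in Perelman's sense. Put
$$g=\frac{\bar g(t)}{4t+1},\qquad \tau=\tfrac14\ln(4t+1),\qquad E=\operatorname{Ric}+2g.$$
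Then $\partial_\tau g=-2E$. All geometric quantities below refer to $g$.

On any closed Riemannian 3-manifold define
$$\rho(x)=\sup\{r\le1:\ \sec\ge-r^{-2}\text{ on }B(x,r)\},\qquad v(x)=\frac{\operatorname{vol}B(x,\rho(x))}{\rho(x)^3}.$$
The function $\rho$ is 1-Lipschitz.

We use the following known facts. Their constants do not depend on the normalized initial metric.

**(F1)** [P1, §§4–5; KL] Every time slice is a disjoint union of 3-spheres and has scalar curvature $R\ge-6$. Surgery does not increase volume, and it removes or inserts only points with $R\ge4t+1$.

**(F2)** (Hamilton–Ivey pinching.) Given $A$, for all sufficiently small $r$, the bound $|\mathrm{Rm}|\le Ar^{-2}$ at a point implies $\sec\ge-(10r)^{-2}$ there.

**(F3)** (Perelman's long-time estimates [P1, 6.3, 6.8, 7.3]; see also [Ba, §3.1].)

- (a) For each $w>0$ there is $\beta(w)\in(0,1)$ such that, for $t\ge t_0(w)$, if $v(x)\ge w$ then $|\mathrm{Rm}|\le\beta^{-2}$ and $\operatorname{inj}\ge\beta$ on $B(x,\beta)$.
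- (b) There are $C_1\ge1$ and $\bar r>0$ such that, for $r\le\bar r$ and $t\ge t_0(r)$, if $\rho(x)\ge r$ and $\operatorname{vol}B(x,r)\ge r^3$ then $|\mathrm{Rm}|\le C_1r^{-2}$ on $B(x,10r)$.

**(F4)** [CM; for surgeries, P2, §1.5] The width $\omega$ of a component of $\bar g(t)$ satisfies $\omega'\le-4\pi+3\omega/(4t+1)$ and does not increase under surgery. Hence the flow is extinct by time $t=O((1+\omega(0))^4)$, that is, by $\tau=O(\log NW)$.

The next lemma is a quantitative form of Hamilton's volume argument [H].

**Lemma 5.** *Let $V_0$ be the initial volume. For every $A$,*
$$\iint_{\{|E|\le A\}}|E|^2\,dV\,d\tau\le(3+A^2)V_0.$$

*Proof.* Put $\sigma=R+6\ge0$. Then
$$\partial_\tau dV=-\sigma\,dV,\qquad \partial_\tau\sigma=\Delta\sigma+2|E|^2-4\sigma.$$
The first equation gives $\iint\sigma\le V_0$. So the region $\{\sigma\ge1,\ |E|\le A\}$ contributes at most $A^2V_0$.

Choose a smooth concave $f$ with $f(\sigma)=\sigma$ on $[0,1]$ and $f=3/2$ on $[2,\infty)$. Integration by parts gives
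$$\frac d{d\tau}\int(2-f(\sigma))\,dV\le-2\int f'(\sigma)|E|^2\,dV+4\int\sigma\,dV.$$
The integral on the left does not increase at a surgery, because its integrand is $1/2$ on the affected regions. Therefore $\iint_{\{\sigma\le1\}}|E|^2\le3V_0$. ∎

## 4. Collapsed regions have small separators

In this section $M$ is a closed oriented Riemannian 3-manifold with $H_1(M;\mathbb Q)=0$.

**Proposition 6.** *For every integer $\kappa\ge2$ there are $\eta_0,w_0>0$ with the following property. Let $X$ be a finite graph whose vertices are points of $M$, with repetitions allowed. Suppose that, for some $C_0$, every vertex $x$ satisfies:*

1. *$v(x)\le w_0$ and $\rho(x)\ge1/C_0$;*
2. *all neighbours of $x$ lie within distance $\eta_0\rho(x)/4$;*
3. *$B(x,\rho(x)/3)$ contains at most $C_0$ vertices, and on it $|\mathrm{Rm}|\le C_0$ and $\operatorname{inj}\ge1/C_0$.*

*Then, for $b\ge b_0(\kappa,C_0)$, one can delete at most $2|X|(\log b)^{1-\kappa}$ vertices so that every remaining component has at most $b$ vertices.*

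Choose a smooth $\tilde\rho$ with $\rho/2\le\tilde\rho\le\rho$ and $|\nabla\tilde\rho|\le1$, and put $\hat g=\tilde\rho^{-2}g$. Write $\hat B$ for $\hat g$-balls and $\mathcal N_\eta$ for open $\hat g$-neighbourhoods. For $t\le1/4$,
$$B(x,t\rho(x)/4)\subset\hat B(x,t)\subset B(x,\rho(x)/3),\qquad \operatorname{vol}_{\hat g}\hat B(x,t)\le27\,v(x).$$

We first enclose collapsed sets by spheres and tori, using Gromov's $\mu$-bubbles [G3].

**Lemma 7.** *For each $\eta\le1/100$ there is $w>0$ with the following property. Let $Y\subset M$ be compact, with $\operatorname{vol}_{\hat g}\hat B(y,1/5)\le w$ for all $y\in Y$. Then there is a smooth compact domain $\Omega$ with $Y\subset\Omega\subset\mathcal N_\eta(Y)$ such that:*

- *every component of $\partial\Omega$ is a sphere or a torus;*
- *the mean curvature of $\partial\Omega$ is at most $C(\eta)/\rho$ in absolute value;*
- *$\partial\Omega\cap\hat B(y,1/10)$ has $\hat g$-area at most 1 for each $y\in Y$.*

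*Proof.* In this proof $C$ depends only on $\eta$. Put $A=200/\eta$. Choose a smooth function $h$ with
$$h=A/\tilde\rho\ \text{ on }\mathcal N_{\eta/3}(Y),\qquad h=-A/\tilde\rho\ \text{ off }\mathcal N_{2\eta/3}(Y),$$
and with $|h|\le A/\tilde\rho$ and $|\nabla h|\le C/\tilde\rho^2$. Let $\Omega$ minimize $\operatorname{Area}(\partial\Omega)-\int_\Omega h$ among all sets of finite perimeter. Its boundary $\Sigma$ is a smooth embedded surface of mean curvature $h$.

*Position.* Let $x\in Y$ and $B=B(x,s)$, for a generic $s\in(\eta\rho(x)/24,\ \eta\rho(x)/12)$. On $B$, the vector field $\nabla d(x,\cdot)^2/(2s)$ has length at most 1. By Laplacian comparison, its distributional divergence is at most $4/s$. Hence
$$\operatorname{Area}(\partial B\setminus\Omega)\le\operatorname{Area}(\Sigma\cap B)+\tfrac4s\operatorname{vol}(B\setminus\Omega).$$
Comparing $\Omega$ with $\Omega\cup B$ gives
$$\operatorname{Area}(\Sigma\cap B)+\int_{B\setminus\Omega}h\le\operatorname{Area}(\partial B\setminus\Omega).$$
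Since $h>4/s$ on $B$, we get $B\subset\Omega$. The same argument for the complement gives $\Omega\subset\mathcal N_\eta(Y)$.

*Area.* For $y\in Y$, compare $\Omega$ with $\Omega\setminus\hat B(y,t)$, choosing $t\in(1/10,1/5)$ by the coarea formula. This gives
$$\operatorname{Area}_{\hat g}\big(\Sigma\cap\hat B(y,1/10)\big)\le Cw.\tag{1}$$

*Topology.* The second variation formula and the Gauss equation give
$$\int_\Sigma|\nabla\varphi|^2+K\varphi^2\ \ge\ \int_\Sigma\big(\tfrac12R-|\nabla h|\big)\varphi^2\ \ge\ -C\int_\Sigma\varphi^2/\tilde\rho^2,$$
where $K$ is the Gauss curvature. We have $\hat K\,d\hat A=(K+\Delta_\Sigma\ln\tilde\rho)\,dA$. Integration by parts therefore yields, in the metric $\hat g$,
$$\int_\Sigma2|\nabla\varphi|^2+\hat K\varphi^2\ge-C\int_\Sigma\varphi^2.\tag{2}$$

Let $D_t$ be the intrinsic $\hat g$-ball of radius $t$ about a point $p\in\Sigma$, and let $l(t)$ be its boundary length. The Fiala–Hartman inequality [SST, Ch. 4] says that, as distributions,
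$$l'(t)\le2\pi\chi(D_t)-\int_{D_t}\hat K.$$
Put $a=1/20$ and $\varphi=(1-d(p,\cdot)/a)_+$. Multiply the inequality by the decreasing function $\psi(t)=\frac2a(1-t/a)$ and integrate. We obtain
$$\int\hat K\varphi^2\le2\pi\int_0^a\chi(D_t)\,\psi(t)\,dt.$$

Suppose $D_{a/8}$ has non-abelian image in $\pi_1(\Sigma,p)$. Then $\chi(D_t)\le1$ for almost all $t$, and $\chi(D_t)\le-1$ for almost all $t\ge a/8$. So $\int\hat K\varphi^2\le-\pi$. By (2), $\operatorname{Area}(D_a)\ge1/C$, which contradicts (1) when $w$ is small. Thus every intrinsic ball of radius $a/8$ has abelian image.

Guth's theorem [Gu] says that a closed surface whose balls of radius $s$ all have area at most $\epsilon_2s^2$ has Urysohn 1-width at most $s$. Here $\epsilon_2>0$ is universal. So by (1), for small $w$, $\Sigma$ has an open cover of multiplicity at most 2 by sets of diameter less than $a/8$.

These sets have abelian image in $\pi_1$. By Gromov's vanishing theorem for amenable covers [G1, §3.1], $\Sigma$ has zero simplicial volume. Its components are therefore spheres and tori. ∎

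*Proof of Proposition 6.* Put $k=4\kappa+4$ and $\eta_j=10^{\,j-k-3}$ for $0\le j\le k$. Choose $w_0$ so that Lemma 7 applies with $w=27w_0$ for each $\eta_j$. Distances in this proof are $\hat g$-distances.

**Claim.** Every subgraph with $m>b_0$ vertices has a nonempty vertex set $A$, with $|A|\le m/2$, that is left by at most $|A|(\log m)^{-\kappa}$ edges.

Granting the claim, cut recursively and charge each cut to its smaller side. A vertex is charged at most
$$\sum_{j\ge0}(\log b+j)^{-\kappa}\le2(\log b)^{1-\kappa}.$$
Deleting one endpoint of each cut edge proves the proposition.

Suppose the claim fails for some subgraph with $m$ vertices, where $m$ is large.

*Step 1: draw a graph of large girth.* We use random sampling, as in separator theorems for fat minors [BLPP]. Consider the random walk on the subgraph that moves to each neighbour with probability $1/(2C_0)$ and otherwise stays put. By Cheeger's inequality, after $\ell=\lceil(\log m)^{2\kappa+2}\rceil$ steps every transition probability is at least $1/(2m)$.

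Let $\Gamma$ be a $4k$-regular graph with girth at least $\gamma=(\log m)^{2/3}$ and with $e^{O(\gamma)}=m^{o(1)}$ vertices [ES]. Subdivide each edge into five segments. Map all vertices of the subdivision to independent uniform vertices of the subgraph. Map each segment to an $\ell$-step walk conditioned on its endpoints.

The law of each walk is at most twice the law of the stationary walk, and disjoint segments give independent walks. So two disjoint segments have vertices within distance $1/5$ with probability at most $4C_0(\ell+1)^2/m$. By a union bound, we can fix an outcome in which this never happens.

Join consecutive vertices of each walk by shortest geodesics, which have length at most $\eta_0$. Disjoint segments now have images more than $1/10$ apart.

*Step 2: choose a scale.* Let $P_1,\dots,P_5$ be the paths of an edge $e$ of $\Gamma$. A *$j$-chain* is a sequence of vertices with steps of length at most $\eta_j$, whose first term is in $P_2$, whose last term is in $P_4$, and whose other terms are in $P_3$.

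Let $n_j(e)$ be the least number of terms of a $j$-chain. Then
$$3\le n_k(e)\le\dots\le n_0(e)\le\ell+1.$$
So some $j<k$ satisfies
$$n_j(e)\le(\ell+1)^{1/k}\,n_{j+1}(e).\tag{3}$$
One value of $j$ works for at least a fraction $1/k$ of the edges. These edges form a subgraph $\Gamma'$ with $q\ge2|V(\Gamma)|$ edges, so $b_1(\Gamma')\ge q/2$. Put $\eta=\eta_j$.

For $e\in\Gamma'$, let $Q_e$ be the broken geodesic through a shortest $j$-chain. Every point of $Q_e$ is within $\eta$ of a vertex of $P_3$. Let $Y$ be the union, over $e\in\Gamma'$, of
$$P_1\cup P_2\cup Q_e\cup P_4\cup P_5.$$
Let $\Omega$ be the domain given by Lemma 7.

*Step 3: many boundary components are long.* Define $\pi:\mathcal N_\eta(Y)\to\Gamma'$ as follows. Send $\mathcal N_\eta(P_1\cup P_2)$ and $\mathcal N_\eta(P_4\cup P_5)$ to the two ends of $e$. Send $\mathcal N_\eta(Q_e)$ to $e=[0,1]$ by $d_2/(d_2+d_4)$, where $d_i$ is the distance to $\mathcal N_\eta(P_i)$. By Step 1, these definitions agree on overlaps.

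There is an evident map $\Gamma'\to Y$ whose composition with $\pi$ is homotopic to the identity. So $H_1(\Omega;\mathbb Q)\to H_1(\Gamma';\mathbb Q)$ is onto. Since $H_1(M;\mathbb Q)=0$, the Mayer–Vietoris sequence shows that $H_1(\partial\Omega;\mathbb Q)\to H_1(\Omega;\mathbb Q)$ is also onto.

Each component of $\partial\Omega$ has $b_1\le2$. Hence at least $q/4$ components carry a nonzero cycle of $\Gamma'$. Each of them *crosses* at least $\gamma$ edges. Here a component crosses $e$ if it contains a path whose interior maps into the interior of $e$ and whose ends map to opposite ends of $e$.

*Step 4: few components cross any one edge.* Take a maximal $\eta$-separated subset of a path crossing $e$. It contains a sequence with steps at most $2\eta$ that starts and ends within $\eta$ of the ends of the path. Move each term by at most $2\eta$ to a vertex of $P_3$, and add end terms in $P_2$ and $P_4$. This gives a $(j+1)$-chain. So the separated set has at least $n_{j+1}(e)/3$ points.

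By hypotheses 1 and 3 and the mean curvature bound, the monotonicity formula applies at each of these points. The component therefore has $\hat g$-area at least $c\,n_{j+1}(e)$ inside $\mathcal N_{2\eta}(Q_e)$, where $c=c(\kappa,C_0)>0$.

By Lemma 7, all of $\partial\Omega$ has area at most $n_j(e)$ in that set. By (3), at most $c^{-1}(\ell+1)^{1/k}=O(\sqrt{\log m})$ components cross $e$.

Counting crossings in two ways gives $\gamma q/4\le O(q\sqrt{\log m})$. This is false for large $m$. ∎

## 5. From the flow to a sequence of graphs

Fix $\varepsilon>0$ and an integer $\kappa\ge1+2/\varepsilon$. Take $\eta_0,w_0$ from Proposition 6. Choose $r\le\min(\bar r,\beta(w_0)/10)$ small enough for (F2) with $A=C_1$, and put $u=\eta_0r/2$.

Choose $t_0$ so that, from time $t_0$ on:

- (F3a) holds for $w=w_0$ and for $w=r^3$;
- (F3b) holds for this $r$;
- surgery avoids all points with $|\mathrm{Rm}|\le C_1r^{-2}$.

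Now fix the scale factor in $g_T$ so large that, for $t\le t_0$, the flow is smooth with $|\mathrm{Rm}|\le1$ and $\operatorname{inj}\ge1$. Then these three statements hold at all times.

Call $x$ *regular* if $|\mathrm{Rm}|\le(10r)^{-2}$ on $B(x,r)$ and $\operatorname{inj}(x)\ge r$. By (F3a),
$$\text{every point within distance }r\text{ of a non-regular point has }v<w_0.\tag{4}$$

### Cells

We observe the flow at times $\tau_i=i\theta$, for a small constant $\theta$. At surgery times we use the post-surgery slice.

A *cell* $c$ is born at one of these times at a regular point $x_c$. It carries the open sets
$$B_c=B(x_c,2u),\qquad B_c^+=B(x_c,r).$$
These are defined in the metric at birth and then kept fixed as point sets.

The cell *dies* at the first $\tau_i$ at which the length of some tangent vector on $B_c^+$ differs from its length at birth by a factor greater than $1.01$.

At each $\tau_i$, first remove the dying cells. Then create cells at a maximal $u$-separated set of regular points lying at distance at least $u$ from all surviving centres.

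**Lemma 8.** *For small $\theta$, the following holds from the birth of $c$ up to and including its death. Surgery does not touch $B_c^+$, lengths on it have changed by a factor at most $1.02$, and*
$$\rho(x_c)\ge10r,\qquad\operatorname{vol}B(x_c,r)\ge2r^3,\qquad|\mathrm{Rm}|\le C_1r^{-2}\text{ on }B(x_c,10r).$$

*Proof.* We use continuity in time. Suppose that so far $\rho(x_c)\ge r$ and the distortion is at most $1.02$. Regularity at birth then gives the volume bound, and (F3b) gives the curvature bound. The curvature bound excludes surgery, and by (F2) it improves the bound on $\rho$ to $10r$.

For $\theta$ a small multiple of $r^2$, the curvature bound also limits the distortion during one step to $1.001$. Each step begins with distortion at most $1.01$, so both assumptions improve strictly. ∎

We use the following notation.

- $G_i$ is the intersection graph of the sets $B_c$ of the cells present after the removals and births at $\tau_i$.
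- $H_i$ is the intersection graph, at time $\tau_i$, of the cells of $G_{i-1}$ and $G_i$ together.
- $D_i$ and $A_i$ are the sets of cells that die and are born at $\tau_i$.
- $O_i$ is the union of the sets $B_c$ for $c\in G_i$. It contains every regular point.

The centres of the cells of $G_i$ stay $u/2$-separated during $[\tau_i,\tau_{i+1}]$: apply Lemma 8 to the younger cell of each pair. By volume comparison, the graphs $H_i$ have degrees at most a constant $\Delta$, and at most $n=O(N)$ vertices.

By (F4) we can choose $J$ with $\log N\le J=O(\log NW)$ such that $G_J$ is empty.

**Lemma 9.** *The total number of cells is $O(N\sqrt J)$.*

*Proof.* Let the cell $c$ live for $\ell_c$ steps. Let $e_c$ be the integral of $|E|^2$ over the balls $B(x_c,3r)$ during its life. These regions have bounded overlap, so Lemma 5 gives $\sum e_c=O(N)$. Also $\sum\ell_c\le nJ$.

The tensor $E$ satisfies the linear equation $\partial_\tau E=\Delta_LE-4E$, where $\Delta_L$ is the Lichnerowicz Laplacian. Consider any step in the life of $c$ after the first. The parabolic mean value inequality bounds $\sup_{B_c^+}|E|$ during this step by a constant times the $L^2$-norm of $E$ on $B(x_c,3r)$ over this step and the previous one.

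Since $c$ dies, and its first step causes distortion at most $1.001$, Cauchy–Schwarz gives $1\le C\sqrt{\ell_ce_c}$. The number of cells is therefore at most
$$C\sum_c\sqrt{\ell_ce_c}\le C\Big(\sum_c\ell_c\Big)^{1/2}\Big(\sum_ce_c\Big)^{1/2}=O(N\sqrt J).\qquad∎$$

### How dying cells are attached

Call $d\in D_i$ *inner* if $B_d\subset O_i$, and *outer* otherwise. Let $\Lambda_i$ consist of the cells $c\in G_i$ such that $\overline{B_c}\not\subset O_i$ or $c$ is adjacent to an outer cell. In particular $\Lambda_0=\emptyset$. Let $Z_i$ be $\Lambda_i$ together with the outer cells.

Put $b=2^{\lceil J^\varepsilon\rceil}$. We may assume $N$ is large, so that $b\ge\max(b_0,J^2)$.

**Lemma 10.**

1. *If $d$ is inner, its neighbours in $G_i$ form a nonempty connected subgraph. Every other neighbour of $d$ is adjacent to this subgraph.*
2. *$\sum_i|\Lambda_{i-1}\triangle\Lambda_i|=O(N\sqrt J)$.*
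3. *There is $S_i\subset Z_i$, of size $O(n/J^2)$, such that every component of $H_i[Z_i\setminus S_i]$ has at most $b$ cells.*
4. *Form a bipartite multigraph whose vertices are the components of $G_i$ and the components of $H_i[Z_i]$. Each component of $G_i[\Lambda_i]$ gives an edge joining the two components that contain it. This multigraph is a forest.*

*Proof.* (1) The connected set $B_d$ is covered by the sets $B_c$ of its neighbours in $G_i$.

(2) Whether $\overline{B_c}\subset O_i$ depends only on which neighbours of $c$ are present. So membership in $\Lambda$ changes only at or next to a cell that is born or dies at step $i-1$ or $i$. Apply Lemma 9.

(3) We check the hypotheses of Proposition 6 for the centres of $Z_i$ at time $\tau_i$. Each centre $x$ is within $7u$ of the complement of $O_i$, so $v(x)<w_0$ by (4). Adjacent centres are within $5u\le\eta_0\rho(x)/4$.

If $y\in B(x,\rho(x)/3)$, then $B(y,\rho(y))\supset B(x,r)$, so $v(y)\ge r^3$. Thus (F3a) bounds the geometry on $B(x,\rho(x)/3)$. Volume comparison bounds the number of centres in this ball. Finally, $(\log b)^{1-\kappa}\le J^{-2}$.

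(4) Let $M$ be the time slice, and put
$$O'=\bigcup_{c\in\Lambda_i}B_c,\qquad O''=O'\cup(M\setminus O_i).$$
The sets $B_c$ with $c\in G_i\setminus\Lambda_i$ have closures inside $O_i$, so $O''$ is open. We have $O_i\cup O''=M$ and $O_i\cap O''=O'$.

Since $H_1(M)=0$, the map $H_0(O')\to H_0(O_i)\oplus H_0(O'')$ is injective. This says that the incidence multigraph of the components of these three sets is a forest.

Every cell of $Z_i$ has $B_c\subset O''$. So the multigraph in (4) is obtained from this forest by splitting vertices and adding or deleting isolated ones. ∎

## 6. Encoding the graphs backwards

**Proposition 11.** *The graph $G_0$ can be described with $O(NJ^{1/2+\varepsilon})$ bits.*

We cannot afford to describe every $G_i$ in full, because a small component might detach and reattach many times. We therefore keep only a partial record.

*Proof.* **Records.** For $U\subset V(G_i)$, the *record* $\mathcal R(i,U)$ is the graph $G_i[U]$ together with one extra vertex for each component of $G_i[\Lambda_i\setminus U]$ that has a neighbour in $U$. Each extra vertex is joined to the neighbours in $U$ of its component. Labels indicate the extra vertices and the cells of $\Lambda_i$.

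The record has $O(|U|)$ vertices and edges. It has two properties.

- **(R1)** It determines $\mathcal R(i,U')$ for any specified $U'\subset U$.
- **(R2)** For any specified $S\subset U$, it determines which cells of $(U\cap\Lambda_i)\setminus S$ lie in the same component of $G_i[\Lambda_i\setminus S]$.

**Marks.** Let $X_i$ be the union of $D_i$, the neighbours of $D_i$, $A_i$, $S_i$, and $\Lambda_{i-1}\triangle\Lambda_i$. By Lemmas 9 and 10,
$$\sum_i|X_i|=O(N\sqrt J).$$
Put $U_0=V(G_0)$, and define inductively
$$U_i'=(U_{i-1}\cup X_i)\cap V(G_i).$$
Call a component of $G_i$ *heavy* if it contains more than $b$ cells of $U_i'$, and *light* otherwise. Let $U_i$ be the part of $U_i'$ in heavy components. Each removal of a mark follows its creation, so
$$\sum_i|U_i'\setminus U_i|\le n+\sum_i|X_i|.$$

The record $\mathcal R(J,U_J)$ is empty, and $\mathcal R(0,U_0)=G_0$. We describe how a decoder passes from $\mathcal R(i,U_i)$ to $\mathcal R(i-1,U_{i-1})$.

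We shall specify a bounded number of subsets of $X_i$ among the $O(n)$ vertices known to the decoder. By the binomial estimate, each costs
$$O(|X_i|\log J+n/J+\log n)\text{ bits.}$$

**Step 1: light components.** Send the records of the light components that meet $U_i'$, in an order fixed in Step 2. This costs $O(\log b)$ bits per cell of $U_i'\setminus U_i$. The decoder now has $\mathcal R(i,U_i')$.

**Step 2: grouping.** Specify $S_i\cap V(G_i)$. Also specify the *terminals*, meaning the cells of $G_i$ adjacent to outer cells.

A *piece* is a component of $G_i[\Lambda_i\setminus S_i]$ that contains a terminal. By (R2), the decoder knows how the terminals outside $S_i$ are divided into pieces. A *group* is a component of $H_i[Z_i\setminus S_i]$. We must convey which pieces lie in the same group.

At most $\Delta|S_i|$ pieces are adjacent to $S_i$. We specify their groups directly, with $O(\log n)$ bits each.

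The other pieces are whole components of $G_i[\Lambda_i]$. By Lemma 10(4), they are the edges of a forest joining components of $G_i$ to groups. Root each nontrivial tree at a component of $G_i$. Call the parent edge of a group its *leading piece*.

Every other piece in the forest is the parent edge of a component of $G_i$. At most $n/b$ of these components are heavy. For them we again specify the group directly.

For light components we use the order of transmission:

1. Send first the light components that have no parent edge.
2. Start a queue with the leading pieces in these components and in the heavy components.
3. For each piece in the queue, send next the light children of its group, and append their leading pieces to the queue.

Every remaining light component is reached, by induction on its distance from the root. To reproduce this process, the decoder needs only the type of each piece and the numbers of light children in unary. This costs $O(1)$ bits per piece.

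**Step 3: outer cells.** A group has at most $b$ cells. So its outer cells, and their edges to each other and to its terminals, cost $O(\log b)$ bits per outer cell. The outer cells in $S_i$, and the edges between $S_i$ and outer cells or terminals, cost $O(|S_i|\log n)$ bits in total.

**Step 4: inner cells.** Choose for each inner cell a neighbour in $G_i$. Specify these neighbours, with their multiplicities, which are at most $\Delta$. Then insert the inner cells one at a time.

By Lemma 10(1), every neighbour already present lies within distance $\Delta$ of the chosen one, along a path of cells known to the decoder. So each insertion costs $O(1)$ bits.

**Step 5: the previous record.** A cell of $H_i$ outside $U_{i-1}\cup X_i$ belongs to both $G_{i-1}$ and $G_i$. It has the same membership in $\Lambda_{i-1}$ and $\Lambda_i$, and it has no neighbour in $D_i$.

Specify and delete $A_i$, correct the labels, and discard isolated extra vertices. The result is $\mathcal R(i-1,(U_{i-1}\cup X_i)\setminus A_i)$. Finally, specify the cells not in $U_{i-1}$ and apply (R1).

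**Total.** Summing over $i$ gives
$$O\Big(N\sqrt J\,(\log b+\log J)+n+J\big(n/J^2+n/b+1\big)\log n\Big)\text{ bits.}$$
We have $\log b=O(J^\varepsilon)$, $b\ge J^2$ and $\log n=O(J)$. So the total is $O(NJ^{1/2+\varepsilon})$ if $J\le N$. If $J>N$, simply list the edges of $G_0$. ∎

## 7. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* At time 0 every point is regular, so the centres of $G_0$ form a $u$-net of $(S^3,g_T)$. Assign each vertex of $T^*$ to a nearest centre. Each centre receives boundedly many vertices. Adjacent vertices go to centres at bounded distance in $G_0$.

Given $G_0$, the labelled complex $T^*$ can therefore be described with $O(N)$ further bits. It determines $T$ by Lemma 4. Now apply Proposition 11 with $J=O(\log NW)$. ∎

*Proof of Corollary 2.* It suffices to show that the width is $O(m)$. A planar polygon inside a tetrahedron of $T$ has area at most 1.

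In case 1, the proper initial segments of a shelling are balls, and their boundaries have at most $2m$ triangles. Pass from each boundary to the next by pushing a disc across one tetrahedron. This gives a sweepout with areas $O(m)$.

In case 2, the embedded complex fills a convex tetrahedron. Slice it by generic parallel planes. Complete each slice to a sphere with the corresponding slice of the removed tetrahedron. Each sphere consists of at most $m$ planar polygons. ∎

**Remark.** We may stop the flow at any step $J\ge\log N$ and send the last record directly. This costs $O((V+1)\log N)$ bits, where $V$ is the volume at time $\tau_J$.

Take $\varepsilon=1/10$ and $J=\lceil(\log N)^{3/2}\rceil$. If $s(N)\ge N^{cN}$ along some sequence, then almost all of these spheres must keep volume at least $c'N$ until time $\tau_J$. By Lemma 5 and its proof, at most of the earlier times $E$ is small outside a set of volume $o(N)$. So factorial growth could come only from spheres whose flow stays almost hyperbolic for a long time.

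## 8. Spheres that are not Mogami

The obstruction is a knot, as in [BZ, Be]. The new point is to count the triangles that meet the knot, instead of its edges.

**Lemma 12.** *Let $T$ be a 3-sphere built from a tree of tetrahedra using $j$ gluings of disjoint triangles. Let $\mathcal L$ be a link in its 1-skeleton, and suppose $q$ triangles of $T$ contain a vertex of $\mathcal L$. Then $\pi_1(|T|\setminus\mathcal L)$ is generated by $q+j$ elements.*

*Proof.* The fundamental group of the dual graph maps onto $\pi_1(|T|\setminus\mathcal L)$. So the group has one generator $x_F$ for each glued triangle $F$.

Suppose $F$ has no vertex on $\mathcal L$, and its two copies share a vertex when they are glued. Let $z$ be the image of that vertex in $T$. The corners at $z$ of the two tetrahedra containing $F$ have already been identified. Hence these tetrahedra are joined by a dual path that crosses only triangles containing $z$, each of which belongs to the tree or was glued earlier.

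Closing this path across $F$ gives a loop in the open star of $z$. The open star is contractible and misses $\mathcal L$. So $x_F$ is a word in earlier generators and can be discarded. At most $q+j$ generators remain. ∎

*Proof of Theorem 3.* Fix a triangulated solid torus whose core lies in the 1-skeleton and misses the boundary. Let $q$ be the number of triangles meeting the core.

Embed this solid torus in $S^3$ so that its core is the connected sum of $q$ trefoils. Extend its triangulation to all of $S^3$ without subdividing it. This is possible because any triangulation of the boundary of a compact 3-manifold extends to the interior. Still only $q$ triangles meet the knot.

Remove a tetrahedron outside the solid torus. Call the resulting ball $B$, and let $f$ be its number of tetrahedra.

(1) Take a stacked sphere with $p$ tetrahedra and replace each by a copy of $B$. The result has $N=pf$ tetrahedra. It is the image of the stacked sphere under a uniformly Lipschitz PL homeomorphism. Stacked spheres are shellable, so its width is $O(N)$.

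The $p$ knots form a split link that meets $pq$ triangles and has $3^{p(q+1)}$ Fox 3-colourings. These colourings are distinct homomorphisms from the link group to $\mathfrak S_3$, and all have the same composition with the sign. Each generator has at most three possible images, so the group needs at least $p(q+1)$ generators. Lemma 12 gives $j\ge p=N/f$.

(2) By Lemma 12, a Mogami sphere contains no copy of $B$. Take a Mogami sphere with $N$ tetrahedra, and replace $p=\lfloor\alpha N\rfloor$ of them by copies of $B$. A sphere has at most $24N$ automorphisms, so there are at least $a(N)\binom Np/(24N)$ inequivalent choices.

In the resulting sphere, every copy of $B$ contains one of the $pf$ new tetrahedra. A copy is determined by the image of one ordered tetrahedron, so there are at most $24f^2p$ copies. Hence each resulting sphere arises from at most $2^{24f^2p}$ choices.

Put $\lambda=\limsup N^{-1}\log a(N)$, which is finite by [M]. For small $\alpha$ we conclude
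$$\limsup\frac{\log s(N)}N\ \ge\ \frac{\lambda+\alpha\log(1/\alpha)-24f^2\alpha}{1+\alpha f}\ >\ \lambda.\qquad∎$$
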